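\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gs}{\mathfrak s}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gl}{\mathfrak l}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\red}{/\!\!/}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Mackey's reduction and Guillemin-Sternberg formula]{Mackey's reduction and Guillemin-Sternberg formula for amenable groups}
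\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an amenable real algebraic group, $H$ an algebraic subgroup, and $\Pi$ any irreducible unitary representation of $G$, with coadjoint orbit $M$. We decompose the restriction of $\Pi$ to $H$, continuous spectrum included, with no properness assumption on $p:M\to\gh^*$. Almost everywhere, the multiplicity is the quantization of the reduced space if this space is compact, and the non compact components contribute $0$ or $\infty$. The same formula holds for induced representations, and for the restriction of a principal series of a reductive group to an amenable algebraic subgroup.

\vskip 0.5\baselineskip

\selectlanguage{french}
\noindent{\bf R\'esum\'e} \vskip 0.5\baselineskip \noindent
Soient $G$ un groupe alg\'ebrique r\'eel moyennable, $H$ un sous-groupe alg\'ebrique, et $\Pi$ une repr\'esentation unitaire irr\'eductible quelconque de $G$, d'orbite coadjointe $M$. Nous d\'ecomposons la restriction de $\Pi$ \`a $H$, spectre continu compris, sans hypoth\`ese de propret\'e. Presque partout, la multiplicit\'e est la quantification de l'espace r\'eduit si celui-ci est compact, et les composantes non compactes contribuent $0$ ou $\infty$. La m\^eme formule vaut pour les repr\'esentations induites, et pour la restriction d'une s\'erie principale d'un groupe r\'eductif \`a un sous-groupe alg\'ebrique moyennable.
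\end{abstract}

\maketitle

\selectlanguage{english}

\section{Introduction}

For a compact group $H$ and a compact Hamiltonian $H$-manifold $M$ with moment map $p$, the Guillemin-Sternberg formula says that the multiplicities in the quantization of $M$ are the quantizations of the reduced spaces $M_\nu=p^{-1}(\nu)/H(\nu)$ (\cite{GS}, \cite{Me}). We use the version with $\rho$-correction \cite{P2}.

Kirillov's orbit method asks for such a formula when $M$ is the coadjoint orbit of an irreducible unitary representation $\Pi$ of a Lie group $G$, and $H$ is a closed subgroup. The known answers are of two kinds. For discrete series and tempered representations of reductive groups, the formula has been proved in situations where $p$ is proper and the spectrum discrete (\cite{P1}, \cite{DV}, \cite{HSY}, \cite{P3}). For nilpotent, completely solvable and exponential groups, the spectrum may be continuous, and the multiplicity is the number of points of $M_\nu$ (\cite{CG}, \cite{Li}, \cite{Fu}). Counting points fails once compact subgroups appear (see \cite{BM} for motion groups). For non exponential solvable groups, the closest result that we know is that of Kouki \cite{Kou}, on the discrete series of a semi-direct product of a torus and a Heisenberg group.

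We solve the problem for all amenable real algebraic groups, that is, compact extensions of solvable ones. For every $\Pi$ and every algebraic subgroup $H$, we have $\Pi|_H=\int\mult(\sigma)\,\sigma\,d\mu(\sigma)$ with an explicit measure class $\mu$. For almost every $\sigma$, with orbit $H\nu$, \emph{the number $\mult(\sigma)$ is the quantization of $M_\nu$ whenever $M_\nu$ is compact}. The non compact components of $M_\nu$ contribute $0$ or $\infty$, and we determine which. The multiplicities are finite if and only if the generic reduced spaces are compact. These statements are proved in Theorem \ref{main} for a class of Hamiltonian manifolds which also contains induced orbits, cotangent bundles, and the orbits of the principal series of reductive groups.

The proof follows Mackey's method \cite{Ma} in the form given by Duflo \cite{Du}, and its symplectic counterpart, due to Ziegler \cite{Zi}. It rests on three facts. The class of manifolds that we quantize is stable under Mackey's reduction. A semi-algebraic Hamiltonian action of a split abelian group is proper on the generic level sets. Finally, the open set on which Mackey's method works contains all compact components of the reduced spaces. The remaining compact problem is treated by Teleman's theorem \cite{Te}. We do not treat non amenable $H$, non algebraic groups, or discrete series of non compact semi-simple groups. So our theorem does not contain the results quoted above for reductive groups.

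\section{Symplectic spinors and polarized manifolds}

An \emph{algebraic group} is an open subgroup of the group of real points of a linear algebraic group. We call it \emph{amenable} if it has the form $H=(K\times\R_+^r)\ltimes H_u$, where $K$ is compact, $\R_+^r$ is the neutral component of a split torus, and $H_u$ is the unipotent radical. For Zariski connected groups this is the usual notion. It passes to algebraic subgroups. We put $N=\R_+^r\ltimes H_u$. An algebraic subgroup of $N$ is connected.

Our induction produces projective representations. So $H$ always comes with a central extension $\tilde H$ by the circle $\T$, which is trivial in the applications. Representations of $H$ are unitary representations of $\tilde H$ in which $\T$ acts by its standard character. Accordingly $\gh^*$ is the affine space of linear forms on $\tilde\gh$ equal to $1$ on the generator of $\T$. We assume that $H$ acts semi-algebraically on $\gh^*$. The same notation is used for subgroups.

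A \emph{semi-algebraic manifold} is a Hausdorff manifold which is the quotient of a semi-algebraic submanifold of some $\R^n$ by a semi-algebraic equivalence relation, the quotient map being a submersion. Subsets, maps and forms are semi-algebraic if their pull-backs are. We use freely semi-algebraic choice, cell decomposition, Sard's theorem, and the analyticity of smooth semi-algebraic functions \cite{BCR}. \emph{Generic} means outside a nowhere dense semi-algebraic set. To \emph{shrink} an $H$-manifold is to remove a closed invariant set of this kind.

\begin{lemma}\label{quot}
Let $X$ be a semi-algebraic $H$-manifold and $A$ a normal algebraic subgroup. After shrinking, $X\to X/A$ is a submersion onto a semi-algebraic manifold.
\end{lemma}

\begin{proof}
Shrink so that the dimension of the $A$-orbits is locally constant. The orbits are then closed. Let $R\subset X\times X$ be the orbit relation. For generic $x$, the fiber of $\overline R$ over $x$ is the closure of the fiber of $R$, hence is $Ax$. The set of points where $R$ is not a submanifold is nowhere dense in $R$ and $A\times A$-invariant, so its projection in $X$ is nowhere dense. Both exceptional sets are $H$-invariant. After removing their closures, $R$ is a closed submanifold, and Godement's criterion applies.
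\end{proof}

Let $V$ be a symplectic vector space, $\cF(V)$ the Schr\"odinger representation of its Heisenberg group, and $e(v)$ the Weyl operators. A \emph{spinor module} on $V$ is a finite multiple of $\cF(V)$ (\cite{Ko}). If $I\subset V$ is isotropic, unitary induction is an equivalence from spinor modules on $I^\perp/I$ to spinor modules on $V$. Write $\cS\mapsto\cS_I$ for its inverse. The following facts are read on the realization of $\cS$ by $\cS_I$-valued half-densities on $V/I^\perp$ (see \cite{LV}).

\begin{itemize}
\item[(S1)] The functor is natural in $(V,I)$ and transitive for $I\subset I'$. It is compatible with the Weyl quantization of quadratic forms whose flow preserves $I$.
\item[(S2)] If $I,I'$ are isotropic and the symplectic form puts $I/(I\cap I')$ and $I'/(I\cap I')$ in duality, the Fourier transform gives a natural isomorphism $\cS_I=\cS_{I'}$.
\item[(S3)] Let $J$ be a positive complex structure and $\cS^J$ the finite dimensional space of vacuum vectors. Identify $I^\perp/I$ with $(I\oplus JI)^\perp$. Multiplication by the Gaussian gives $(\cS_I)^J=\cS^J$.
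\end{itemize}

A \emph{spinor bundle} $\cS$ on a symplectic manifold or orbifold is a bundle of spinor modules on its tangent spaces. In the compact case, its quantization is the Riemann-Roch number of the vacuum bundle $\cS^J$, for any positive almost complex structure $J$. If $\cS$ comes from a metaplectic structure and a Kostant line bundle $L$, then $\cS^J=L\otimes\kappa^{1/2}$, with $\kappa$ the canonical bundle. This is the $\rho$-correction.

Let $\cX(H)$ be the set of pairs $(\nu,\tau)$ of the following kind. The form $\nu\in\gh^*$ has a solvable stabilizer $\gh(\nu)$, and $\tau$ is a spinor module on $\gh/\gh(\nu)$ with a compatible action of $\tilde H(\nu)$, given up to isomorphism. We require that $\xi\in\tilde\gh(\nu)$ act by $i$ times the sum of $\nu(\xi)$ and of the Weyl quantization of the quadratic Hamiltonian of ${\rm ad}\,\xi$. We also require $\tau$ to be irreducible under $\tilde H(\nu)$ and the Weyl operators together. Thus $\tau$ is the tensor product of $\cF(\gh/\gh(\nu))$ with an irreducible genuine representation, of differential $i\nu$, of the metaplectic cover of the stabilizer. It defines an equivariant spinor bundle on the orbit $H\nu$.

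If $H$ is compact, $\nu$ is regular and the vacuum bundle on $H\nu$ is holomorphic, of weight $\nu-\rho$. It has no higher cohomology, and we denote its space of sections by $Q(H\nu,\tau)$. By the Borel-Weil theorem, and Clifford theory if $H$ is not connected, this is a bijection from $\cX(H)/H$ to $\widehat H$.

Let $M$ be a Hamiltonian $H$-manifold with moment map $p$ and equivariant spinor bundle $\cS$. Let $(\nu,\tau)\in\cX(H)$ and $O=H\nu$. For $m\in p^{-1}(\nu)$, the subspace $I_m=\gh\cdot(m,\nu)$ of $T_mM\oplus\overline{T_\nu O}$ is isotropic. The \emph{local data} of $M_\nu$ at $m$ are the symplectic slice $V_m=I_m^\perp/I_m$ and the spinor module $(\cS_m\otimes\bar\tau)_{I_m}$, with the action of the stabilizer $H_m$. In comparing local data, we divide $H_m$ by any connected normal subgroup which acts trivially on them. We call $\nu$ \emph{quasi-regular} if $\gh_m$ acts trivially on $V_m$ for all $m\in p^{-1}(\nu)$. This is so if $p$ has constant rank near $p^{-1}(\nu)$.

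We now define the manifolds to be quantized. Let $W$ be a symplectic vector space, and $\Gamma(W)$ the group of unitary operators on $\cF(W)$ which normalize the Heisenberg group. It is an extension of the affine symplectic group by $\T$. It acts on $W$, with moment map given by Weyl symbols, and on the spinor bundle $W\times\cF(W)$. Let $C$ be a compact group, and $Y$ a connected orbit attached to an element of $\cX(C)$, with Borel-Weil space $Q(Y)$. Put
$$F=W\times Y,\qquad \Gamma=\Gamma(W)\times_\T\tilde C,\qquad Q(F)=\cF(W)\otimes Q(Y),$$
and let $\cS_F$ and $p_F$ be the spinor bundle and the moment map of $F$.

Let $P\to X$ be a principal $\Gamma$-bundle on which $\tilde H$ acts, the two circles $\T$ acting in the same way. The reduced manifold
$$U=(T^*P\times F)\red\Gamma$$
is a Hamiltonian $H$-manifold. It is an affine bundle under $T^*X$ over $P\times_\Gamma F$. The vertical subbundle $D$ is isotropic and $D^\perp/D=TF$. So the condition $\cS_D=\cS_F$ defines an equivariant spinor bundle $\cS$ on $U$. Let $Q(U)$ be the representation of $H$ in the square integrable half-densities on $X$ with values in $P\times_\Gamma Q(F)$. We require that $P/\T\to X$, the map $U\to P\times_\Gamma F$, the symplectic form, the moment map and the actions of $H$ be semi-algebraic. A finite disjoint union of such $U$ is called a \emph{polarized $H$-manifold}. Shrinking $X$ replaces $U$ by a dense open subset and does not change $Q(U)$.

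If $S\subset H$ is an algebraic subgroup and $U$ a polarized $S$-manifold, then $\Ind_S^HU=(T^*H\times U)\red S$ is polarized by $\tilde H\times_{\tilde S}P$, and its quantization is $\Ind_S^HQ(U)$.

\begin{lemma}\label{change}
Let $W=T^*\R^k\oplus W'$, let $I$ be the cotangent space at $0$, and let $F'=W'\times Y$, with group $\Gamma'$. The following structures are equivalent, and give the same $U$, $\cS$ and $Q(U)$.
\begin{enumerate}
\item A polarization with fiber $F$ over $X$, with an $H$-invariant field of $k$-dimensional isotropic directions in the affine bundle $P\times_\Gamma W$.
\item A polarization with fiber $F'$ over a bundle $X'\to X$ with fiber $\R^k$, with an $H$-stable family of trivializations of its principal bundle, local over $X$, such that in each fiber two of them differ by an affine change of $t\in\R^k$ and a gauge transformation
\begin{equation}\label{gauge}
t\mapsto e^{iq(t)}e(\ell(t))\gamma .
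\end{equation}
Here $q$ is a real polynomial of degree at most $2$, $\ell:\R^k\to W'$ is linear, and $\gamma\in\Gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cF(W)=L^2(\R^k,\cF(W'))$. The stabilizer $\Gamma_I$ of the direction $I$ in $\Gamma$ is made of the affine changes of variable composed with the multiplications (\ref{gauge}). It thus acts on the trivial bundle $\R^k\times\Gamma'$, whose polarized manifold is $F$. This is the given action of $\Gamma_I$ on $F$, because the moment map of each generator is its Weyl symbol. The actions on the spinor bundles agree by (S1). Both structures are therefore equivariant principal $\Gamma_I$-bundles $P_I$ over $X$. The bundle over $X'$ is $P_I\times_{\Gamma_I}(\R^k\times\Gamma')$, and we conclude by reduction and induction in stages.
\end{proof}

Passing from (1) to (2) will be called \emph{polarizing along $I$}.

\section{Compact groups and Teleman quantization theorem}

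In this section $H=K$ is compact. We choose an invariant origin in $\gk^*$ and an invariant scalar product, and identify $\gk^*$ with $\gk$. A \emph{piece} is a polarized manifold $T^*\R^b\times\Ind_S^KF$, where $S\subset K$ is closed and acts on $F$ through a homomorphism $\tilde S\to\Gamma$. Explicitly,
$$\Ind_S^KF=\{(k,\eta,f)\in K\times\gk^*\times F,\ \eta|_\gs=p_F(f)\}/S,\qquad p(k,\eta,f)=k\eta .$$
The compact group $S$ fixes a point of $W$, which we take as origin, and a positive complex structure on $W$. Signs are chosen so that a torus acting on $\C^n$, with weight $a_j$ on the function $z_j$, has moment map $\frac12\sum a_j|z_j|^2$.

Let $(\nu,\tau)\in\cX(K)$ and $O=K\nu$. The K\"ahler manifold $\cY=F\times\overline O$ has moment map $\Phi(f,\xi)=p_F(f)-\xi|_\gs$. The reduced space of the piece at $\nu$ is
$$T^*\R^b\times Z,\qquad Z=\Phi^{-1}(0)/S .$$
For $b=0$, its local data are those of the reduction of $\cY$ by $S$. This follows from (S2), applied to $I_m$ and $D+\gs\cdot(m,\nu)$.

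Let $E$ be the vacuum bundle of $\cY$. If $\beta\in\gs$ fixes $y\in\cY$, and has weights $a_j$ on the holomorphic cotangent space at $y$, then $\beta$ acts on $E_y$ with the single weight
\begin{equation}\label{kostant}
\langle\Phi(y),\beta\rangle+\tfrac12\textstyle\sum_j a_j .
\end{equation}
The line bundle $(\det E)^2\otimes\kappa^{-{\rm rk}\,E}$ is ample, with moment map a positive multiple of $\Phi$. By the Kempf-Ness theorem (see \cite{Sj}), $Z$ is the quotient of the semi-stable set of $\cY$ by $S_\C$. Let $\cE$ be the invariant direct image of $E$ on $Z$.

The unstable set has the Kirwan-Ness stratification. Each stratum is attached to some $\beta\neq0$ in $\gs$, and contains a point $y$ fixed by $\beta$ with $\Phi(y)=\beta$. Its tangent space at $y$ is spanned by $\gs_\C\cdot y$ and the directions with $a_j\geq0$. Let $\mathcal N$ be its normal bundle.

\begin{theorem}\label{teleman}
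{\rm (\cite[\S2]{Te}; see \cite{HL} for varieties projective over an affine one.)}
If, for each unstable stratum, the weights of $\beta$ on $(E\otimes\det\mathcal N)_y$ are positive, then $H^q(\cY,E)^S=H^q(Z,\cE)$ for all $q$.
\end{theorem}

For disconnected $S$ or $\cY$, one applies this to the neutral component of $S$ and to each component of $\cY$, and takes invariants. The estimate in the next proof is that of Paradan and Vergne (\cite{P2}, \cite{PV}); compare \cite[3.10]{Te}.

\begin{proposition}\label{piece}
Assume that the generic stabilizer of $\gk$ on $\Ind_S^KF$ is abelian. Then $H^q(Z,\cE)=0$ for $q>0$, and the multiplicity of $Q(K\nu,\tau)$ in $\Ind_S^KQ(F)$ is $\dim H^0(Z,\cE)$.
\end{proposition}

\begin{proof}
The bundle $E$ has no higher cohomology, and $H^0(\cY,E)$ is dense in $Q(F)\otimes Q(K\nu,\tau)^*$. By Frobenius reciprocity, it suffices to check the hypothesis of Theorem \ref{teleman}.

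Write $y=(f,\xi)$ and $\eta=\xi+\beta\in\gk$. Then $m=(1,\eta,f)$ is a point of $\Ind_S^KF$ fixed by $\beta$. If $\beta$ acts by rotations on a real vector space $L$, let $n(L)$ be the sum of the absolute values of the rotation speeds. The weight of $\beta$ on $\det\mathcal N_y$ is $\sum_{a_j<0}|a_j|-n(\gs)$. By (\ref{kostant}), the weight on $(E\otimes\det\mathcal N)_y$ is
$$w=|\beta|^2+\tfrac12n(T_fF)+\tfrac12n(\gk)-n(\gs).$$
Let $\gl=\gk(\eta)$, and let $\mathcal C$ be the connected component of $m$ in the inverse image under $p$ of a small ball of $\gl$ centered at $\eta$. This is the symplectic cross-section, and $K\mathcal C$ is open. The tangent space at $m$ is isomorphic to $(\gk/\gs)^2\oplus T_fF$, and also to $\gk/\gl\oplus T_m\mathcal C$. Hence
$$w=|\beta|^2-\tfrac12n(\gl)+\tfrac12n(T_m\mathcal C).$$

Both $\beta$ and $\eta$ lie in the Cartan subalgebra $\gk(\xi)$. Order the roots by $\xi$. Let $\rho_\gl$ be the half sum of the positive roots of $\gl$, and $\xi_\gl$ the projection of $\xi$ on their span. The projection of $\beta$ is $-\xi_\gl$, so $\frac12n(\gl)=\langle\xi_\gl,\rho_\gl\rangle$. Since $\xi$ is regular and integral on the coroots, $\xi_\gl-\rho_\gl$ is dominant for $\gl$. Therefore
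$$|\beta|^2\geq|\xi_\gl|^2\geq\langle\xi_\gl,\rho_\gl\rangle,$$
and $w\geq0$. If $w=0$, then $\beta=-\xi_\gl$ is a non zero element of $[\gl,\gl]$ and acts trivially on $\mathcal C$. The semi-simple ideal of $\gl$ generated by $\beta$ then acts trivially on $\mathcal C$. This contradicts the hypothesis.
\end{proof}

Call a piece \emph{proper} if $b=0$ and $\C[W]^S=\C$.

\begin{lemma}\label{flow}
A piece which is not proper carries a complete flow which preserves $p$ and the Liouville measure, and has no non empty invariant open set of finite volume.
\end{lemma}

\begin{proof}
If $b>0$, take a translation of $T^*\R^b$. Otherwise, let $R$ be an invariant polynomial on $W$, homogeneous of degree $k>0$, and write $u+iv=(1+|z|^2)^{-k/2}R$. Up to the sign convention,
$$\{u,v\}=(1+|z|^2)^{-k}\left(|R'|^2-\frac{k^2|R|^2}{1+|z|^2}\right),\qquad |R'|^2=\sum_j\left|\frac{\partial R}{\partial z_j}\right|^2 .$$
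Euler's identity gives $k|R|\leq|z||R'|$, so this bracket is non negative, and positive almost everywhere. The Hamiltonian field of $v$ is bounded and $S$-invariant. It induces on the piece a complete Hamiltonian flow preserving $p$. The bounded function $u$ is strictly monotone along almost every trajectory. This is impossible on an invariant set of finite positive volume.
\end{proof}

Say that a semi-algebraic Hamiltonian $H$-manifold $M$, with an equivariant spinor bundle, is \emph{generically polarized} if it is given with a dense open invariant subset $U$ which is polarized, with the same spinor bundle. We put $Q(M)=Q(U)$.

\begin{proposition}\label{compact}
Let $M$ be a generically polarized $K$-manifold whose generic infinitesimal stabilizers are abelian. After shrinking, $U$ is a finite disjoint union of pieces $U_i$. For every $(\nu,\tau)\in\cX(K)$, the multiplicity of $Q(K\nu,\tau)$ in $Q(M)$ is
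\begin{equation}\label{sum}
\sum_i\dim L^2(\R^{b_i})\cdot\dim H^0(Z_i,\cE_i),
\end{equation}
with $\infty\cdot0=0$. Moreover:
\begin{enumerate}
\item For any $\nu\in\gk^*$, the union $M_\nu^c$ of the compact connected components of $M_\nu$ is the union of the $Z_i$ over the proper pieces.
\item The other terms of (\ref{sum}) are $0$ or $\infty$.
\item If $\nu$ is quasi-regular, the local data make $M_\nu^c$ a symplectic orbifold with a spinor bundle. Its quantization is the sum of the terms of (\ref{sum}) coming from proper pieces.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{quot} and cell decomposition, we may assume that $X/K$ is a finite disjoint union of cells $\R^b$. Parallel transport along rays, for invariant connections on $X\to X/K$ and on $P$, trivializes both bundles over each cell. This gives the pieces, and (\ref{sum}) follows from Proposition \ref{piece}. The space $H^0(\cY,E)^S$ is a torsion free module over $\C[W]^S$, which proves (2).

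On a proper piece, the quadratic moment map of $W$ vanishes only at $0$, by the Kempf-Ness theorem. So $p$ is proper on this piece, which is therefore closed as well as open in $M$, and $Z_i$ is projective. Let $M^\infty$ be the complement of the proper pieces. Suppose that $M^\infty_\nu$ has a compact component. Its inverse image in $p^{-1}(K\nu)$ has a relatively compact open neighborhood $\Omega$ in $M^\infty$ whose boundary does not meet $p^{-1}(K\nu)$. The open set $\Omega\setminus p^{-1}(p(\partial\Omega))$ is non empty and has finite volume. By density it meets a non proper piece. The intersection is invariant under the flow of Lemma \ref{flow}, since a trajectory on which $p$ is constant cannot cross $\partial\Omega$. This contradiction proves (1).

Let $\nu$ be quasi-regular and $y\in\Phi^{-1}(0)$. Then $T_y\cY=(\gs/\gs_y)_\C\oplus V_y$, and $\gs_y$ acts trivially on the slice $V_y$. By the slice theorem, $Z_i$ is a K\"ahler orbifold. Each $\beta\in\gs_y$ has $\sum a_j=0$, so it acts trivially on $E_y$ by (\ref{kostant}). By (S3), $\cE_i$ is the sheaf of sections of the vacuum bundle of the local data. Now (3) follows from Kawasaki's Riemann-Roch theorem \cite{Ka} and the vanishing of higher cohomology.
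\end{proof}

Whether or not $\nu$ is quasi-regular, we define the quantization of the compact part by the usual formula for K\"ahler quotients (\cite{Sj}, \cite{Te}):
\begin{equation}\label{defQ}
Q(M_\nu^c,\tau):=\sum_{i\ {\rm proper}}\ \sum_q(-1)^q\dim H^q(Z_i,\cE_i).
\end{equation}

\section{Mackey reduction}

Let $H$ be amenable, with $N\neq\{1\}$. We choose a normal subgroup $A\subset N$ as follows. If $H_u\neq\{1\}$, the commutator of $\tilde H$ is an invariant alternating form on the center of $H_u$. Let $A$ be its kernel if this is non trivial, and the whole center otherwise. If $H_u=\{1\}$, let $A=N$. Then $\tilde A$ is central in $\tilde H$, because $H$ acts on $\ga^*$ by translations, and a semi-algebraic homomorphism from $K\times\R_+^r$ to a vector group is trivial. So there are two cases. Fix $\chi\in\ga^*$, with stabilizer $H_\chi$.

\emph{Case I: $\tilde A$ is abelian.} Put $H'=H_\chi/A$ and $\tilde H'=\tilde H_\chi/\ker e^{i\chi}$. For a representation $\sigma'$ of $H'$, put $\Psi_\chi(\sigma')=\Ind_{H_\chi}^H\sigma'$. For a Hamiltonian $H$-manifold $M$, with moment map $p_A$ for $A$, put $M'=p_A^{-1}(\chi)/A$.

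\emph{Case II: $\tilde A$ is a Heisenberg group.} Then $A$ is simply transitive on $\ga^*$, and $H=H_\chi\ltimes A$. Put $H'=H_\chi$. Let $\tilde H'$ be the group of pairs $(h,\gamma)\in\tilde H_\chi\times\Gamma(A)$ inducing the same automorphism of $\tilde A$, divided by the diagonal circle. Put $\Psi_\chi(\sigma')=\cF(A)\otimes\sigma'$, where $h$ acts by $\gamma\otimes\sigma'(h,\gamma)$. Put $M'=p_A^{-1}(\chi)$. Then $M=A\times M'$ as a symplectic manifold, and a spinor bundle on $M$ is of the form $\cF(A)\otimes\cS'$.

In both cases $H'$ is amenable, the corresponding group $N'$ is the image of $N_\chi$, and $\dim N'<\dim N$. The $H$-orbits in $\ga^*$ are locally closed. By Mackey's theory \cite{Ma}, $\widehat H$ is the disjoint union of the sets $\Psi_\chi(\widehat{H'})$, for $\chi$ in $\ga^*/H$, and $\Psi_\chi$ is injective. If $\nu\in\gh^*$ extends $\chi$, its restriction to $\tilde\gh_\chi$ defines $\nu'\in\gh'^*$. The next lemma is the classical side of this theory (compare \cite{Du}, \cite{Zi}).

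\begin{lemma}\label{dict}
{\rm (a)} The $H$-orbits in $\gh^*$, in $\gn^*$ and in $\cX(H)$ lying over $H\chi$ correspond bijectively to the $H'$-orbits in $\gh'^*$, in $\gn'^*$ and in $\cX(H')$. If $O'=H'\nu'$ is polarized with spinor bundle $\tau'$, then $O=H\nu$ is polarized with spinor bundle $\tau$, and $Q(O)=\Psi_\chi(Q(O'))$.

{\rm (b)} For any $M$, we have $M_\nu=M'_{\nu'}$. Suppose that $M'$ is a manifold and, in Case I, that the modules $(\cS_m)_{\ga\cdot m}$ descend to a spinor bundle $\cS'$ on $M'$. Then the local data are the same.
\end{lemma}

\begin{proof}
In Case II, we have $O=A\times O'$ and $\tau=\cF(A)\otimes\tau'$, and we add the factor $A$ to $W$. The reduction of $\cF(A)\otimes\overline{\cF(A)}$ by the diagonal is naturally $\C$. This gives all the assertions.

In Case I, we have $({\rm ad}\,\tilde\ga)^2=0$ on $\tilde\gh$, so $A\nu=\nu+\gh_\chi^\perp$. The same holds with $\gn$ in place of $\gh$. This gives the bijections of orbits in $\gh^*$ and $\gn^*$, and the equalities $O=\Ind_{H_\chi}^HO'$, $H'(\nu')=H(\nu)/A(\nu)$ and $M_\nu=M'_{\nu'}$. The subspace $\ga\cdot\nu$ of $T_\nu O$ is isotropic, with reduction $T_{\nu'}O'$. By (S1), and since $A(\nu)$ is connected, $\tau\mapsto\tau'=\tau_{\ga\cdot\nu}$ gives the bijection on $\cX$. The induced polarization of $O$ has spinor bundle $\tau$ by transitivity.

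Finally, the local data of $M'_{\nu'}$ are obtained by reducing along
$$I'=(\ga\cdot m\oplus\ga\cdot\nu)+\gh_\chi\cdot(m,\nu).$$
We have $I_m\cap I'=\gh_\chi\cdot(m,\nu)$. The quotients of $I_m$ and $I'$ by this subspace are $\gh/\gh_\chi$ and $\ga\cdot\nu=\gh_\chi^\perp$, which are in duality. We apply (S2).
\end{proof}

Now let $M$ be generically polarized, and assume that $p_A$ has the same rank $j$ at all generic points. Then $\Sigma=p_A(M)$ has dimension $j$. We call $\chi\in\Sigma$ \emph{general} if it avoids a suitable invariant semi-algebraic subset of dimension less than $j$. The inverse image of such a subset is negligible in $M$. If $\chi$ is general, $\Sigma$ is a manifold near $\chi$, the map $M\to\Sigma$ is a submersion along $p_A^{-1}(\chi)$, and $U$ is dense in this fiber.

\begin{lemma}\label{proper}
In Case I and for general $\chi$, the group $A$ acts on $p_A^{-1}(\chi)$ through a free and proper action of a quotient group. Hence $M'$ is a semi-algebraic Hamiltonian $H'$-manifold.
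\end{lemma}

\begin{proof}
At each point of the fiber, $\ga_m$ is the annihilator of $T_\chi\Sigma$, and $A_m$ is connected. So the stabilizer is constant along the fiber. The set of $\chi$ where the quotient group does not act properly is semi-algebraic. Suppose that it contains an open subset of $\Sigma$. Choose an algebraic subgroup $A_1\subset A$ of dimension $j$, transversal to the stabilizers over a smaller open subset, and a basis $e_1,\dots,e_j$ of its Lie algebra. The corresponding components $c_1,\dots,c_j$ of $p_A$ are local coordinates on $\Sigma$.

For each $c$ there are points $m_k$ over $c$, and $a_k\to\infty$ in $A_1$, such that $m_k$ and $a_km_k$ converge. Choose the limits semi-algebraically in $c$. For $c$ in a small box, they lie in two fixed relatively compact coordinate balls. A second semi-algebraic choice, followed by cell decomposition, gives smooth semi-algebraic maps $m(c,s)$ and $a(c,s)$, defined for $c$ in a smaller box and $0<s<\epsilon$, with the following properties. The point $m(c,s)$ lies over $c$. The points $m(c,s)$ and $a(c,s)m(c,s)$ stay in the two balls. For each $c$, $a(c,s)\to\infty$ as $s\to0$.

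Write $a=\exp(\sum t_ie_i)$, and let $\omega$ be the symplectic form. The definition of the moment map gives
$$(am)^*\omega-m^*\omega=\pm\sum_idt_i\wedge dc_i .$$
Restrict this to a rectangle where only $c_i$ and $s$ vary. Both forms on the left are absolutely integrable there. Indeed a bounded semi-algebraic map from a rectangle to $\R^2$ has an integrable Jacobian, since its finite fibers have bounded cardinality. Hence $\int_0^\epsilon|\partial_st_i|\,ds$ is finite for almost all $c$ and all $i$. This contradicts $a\to\infty$.
\end{proof}

\begin{proposition}\label{step}
For general $\chi$, the manifold $M'$ carries the spinor bundle $\cS'$ of Lemma \ref{dict} and is generically polarized. We have
\begin{equation}\label{mackey}
Q(M)=\int^\oplus_{\Sigma/H}\Psi_\chi\big(Q(M')\big)\,d\chi ,
\end{equation}
where $d\chi$ is the image of the class of the Liouville measure.
\end{proposition}

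\begin{proof}
We modify the polarization of $U$ in three steps, shrinking $X$ whenever this makes a dimension locally constant. For $x\in X$, let $W_x$ be the fiber of $P\times_\Gamma W$, and $\vec W_x$ its vector space of directions. The stabilizer $A_x$ acts on $P_x/\T$ through a semi-algebraic homomorphism. Its component in the compact group $C$ is trivial, since $A_x$ has no compact algebraic quotient.

\emph{Step 1: making $A_x$ act on $W_x$ by translations.} Suppose that $A_x$ acts non trivially on $\vec W_x$. If $A$ is unipotent, this action is unipotent. Let $I_x$ be the intersection of $\ga_x\cdot\vec W_x$ with its orthogonal, the space of fixed vectors. It is isotropic, and non zero by Engel's theorem. If $A=\R_+^r$, the action is diagonalizable over $\R$. After shrinking, $A_x$ and its weights are locally constant, since there are only countably many possibilities. They are $H$-invariant since $A$ is central. Fix a lexicographic order for each subgroup which occurs, and let $I_x$ be the sum of the positive weight spaces. In both cases $I_x$ is an $H$-invariant field. We polarize along it. This lowers $\dim W$, so after finitely many repetitions $\tilde A_x$ acts on $P_x$ through the Heisenberg group of $W$.

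\emph{Step 2: making $A$ act trivially on the base.} By Lemma \ref{quot}, we may assume that $B=X/A$ is a manifold. Locally on $B$, choose a section $u(b)$ of $P\to B$, lying over $x(b)\in X$. Choose also a subspace $\ga_1\subset\tilde\ga$ complementary to $\tilde\ga_{x(b)}$, which may depend smoothly on $b$. Then $(b,t)\mapsto\exp(t)u(b)$, $t\in\ga_1$, trivializes $P$. The group $\tilde H$ permutes these trivializations.

Compare two of them, with $u_2=\exp(t_0)u\gamma$ and $t_0\in\ga_1$. Write $t\in\ga_2$ as $\ell_1(t)+\ell_2(t)$, according to $\tilde\ga=\ga_1\oplus\tilde\ga_x$. Since commutators in $\tilde A$ lie in $\T$,
$$\exp(t)u_2=\exp(\ell_1(t)+t_0)\exp(\ell_2(t))\,u\,e^{iq(t)}\gamma$$
with $q$ of degree at most $2$. By Step 1, $\exp(\ell_2(t))$ acts on $u$ by a Weyl operator and a phase which are linear in $t$. So the transition has the form (\ref{gauge}). By Lemma \ref{change}, $U$ is polarized over $B$, with $W$ replaced by $T^*\ga_1\oplus W$. The same computation shows that $\tilde A$ acts through the Heisenberg group of this new space. We rename $B$ as $X$.

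\emph{Step 3.} In Case II, $A$ now acts on $W_x$ by translations along a symplectic subspace isomorphic to $A$. Thus $W_x=A\times W'_x$, where $W'_x$ is the set on which $p_A=\chi$. So $U'$ is polarized over $X$ with fiber $W'\times Y$, and $Q(U)=\cF(A)\otimes Q(U')$.

In Case I, the translations form an invariant isotropic field, and we polarize along it. Then $\tilde A$ acts on $P_x$ by a character $e^{i\phi(x)}$, and $p_A$ is the pull-back of the equivariant map $\phi:X\to\ga^*$. The group $A$ acts on $U$ by adding the covectors $d\langle\phi,\xi\rangle$, $\xi\in\ga$. For general $\chi$, these span the conormal bundle of $\phi^{-1}(\chi)$. Hence $U'$ is the polarized manifold defined by the restriction of $P$ to $\phi^{-1}(\chi)$. By (S1), its spinor bundle is $(\cS_m)_{\ga\cdot m}$. In particular the stabilizer of $m$ in $\ker e^{i\chi}$ acts trivially on this module. By density this holds on all of $p_A^{-1}(\chi)$, so $\cS'$ is defined on $M'$. Fubini's theorem for $\phi$ writes $Q(U)$ as the integral of the spaces $Q(U')$ over $\Sigma$, and this is the spectral decomposition for $\tilde A$. The imprimitivity theorem gives (\ref{mackey}).

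It remains to see that the new data are semi-algebraic. This is clear in Step 1. The affine bundle of Step 2 is the image of $U$ in $(P\times_\Gamma W)\times\ga^*$, and the final one is its reduction by $A$ at $\chi$. The $C$-bundle is only divided by $A$ and pulled back. When $A=\R_+^r$, the affine structure of Step 2 involves the logarithm on $A$, but this variable disappears in the quotient by $A$.
\end{proof}

\section{Duflo parametrization and multiplicity formulae}

Lemma \ref{dict} and induction on $\dim N$, starting from the compact case, give the following. The group $H$ is of type I. For each $(\nu,\tau)\in\cX(H)$, the orbit $H\nu$ is polarized, with spinor bundle $\tau$. Its quantization $Q(H\nu,\tau)$ is irreducible, and we obtain a bijection from $\cX(H)/H$ onto $\widehat H$. This is Duflo's parametrization \cite{Du}, written with spinor modules. Moreover the map $\widehat H\to\gn^*/H$ given by $\nu\mapsto\nu|_\gn$ has countable fibers.

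Let $M$ be a generically polarized $H$-manifold, and $p_N$ the moment map for $N$. Take the image of the class of the Liouville measure under $M\to\gn^*/H$, and integrate against it the counting measures on the fibers of $\widehat H\to\gn^*/H$. This defines a measure class $\mu$ on $\widehat H$.

\begin{theorem}\label{main}
Let $H$ be an amenable algebraic group and $M$ a generically polarized $H$-manifold. Assume that, at generic points $m$, the algebra $\gh_m$ is solvable and $\dim Nm$ takes a single value. Then
$$Q(M)=\int^\oplus_{\widehat H}\mult(\sigma)\,\sigma\,d\mu(\sigma).$$
For $\mu$-almost every $\sigma=Q(H\nu,\tau)$, the space $M_\nu$ with its local data is a reduced space of a manifold as in Proposition \ref{compact}, for a compact group, and $\mult(\sigma)$ is given by (\ref{sum}). In particular:
\begin{enumerate}
\item The space $M_\nu$ is Hausdorff, and the union $M_\nu^c$ of its compact components is a finite union of projective varieties. If $\nu$ is quasi-regular, the number $Q(M_\nu^c,\tau)$ of (\ref{defQ}) is the Riemann-Roch number of the symplectic orbifold $M_\nu^c$, with the spinor bundle given by the local data.
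\item If $M_\nu$ is compact, then $\mult(\sigma)=Q(M_\nu,\tau)$. If it is empty, then $\mult(\sigma)=0$.
\item In general $\mult(\sigma)=Q(M_\nu^c,\tau)$, unless $H^0(Z_i,\cE_i)\neq0$ for some non proper piece, in which case $\mult(\sigma)=\infty$.
\end{enumerate}
Finally, the following are equivalent: $\mult$ is finite $\mu$-almost everywhere; $M_\nu$ is compact $\mu$-almost everywhere; $M_{p(m)}$ is compact for generic $m\in M$.
\end{theorem}

\begin{proof}
We argue by induction on $\dim N$. If $N=\{1\}$, this is Proposition \ref{compact}. For the last assertion, note that a non proper piece has a non zero quantization. It therefore produces an infinite multiplicity, and $M_{p(m)}$ is non compact for every point $m$ of this piece. So each of the three conditions means that all pieces are proper.

Let $N\neq\{1\}$, and let $d$ be the generic value of $\dim Nm$, which is the rank of $p_N$. By analyticity, $p_A$ has a single generic rank on each connected component of $M$. Let $M(j)$ be the union of the components where this rank is $j$. Suppose that $p_N(M(j))\cap p_N(M(j'))$ has dimension $d$. It then contains a submanifold, open in $p_N(M)$ and made of regular values, on which the restriction map $\gn^*\to\ga^*$ has constant rank. This rank equals both $j$ and $j'$. So, for almost every $\sigma$, the fiber $p^{-1}(\nu)$ meets only one $M(j)$, and we may assume $M=M(j)$.

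Let $\chi$ be general. By Proposition \ref{step}, $M'$ is a generically polarized $H'$-manifold. Its generic points come from generic points $m$ of $M$, and their stabilizers are quotients of the groups $H_m$. Their $N'$-orbits have dimension $d-\dim N\chi-j$ in Case I, and $d-\dim A$ in Case II. So the theorem holds for $M'$, with a measure class $\mu'$.

By Lemma \ref{dict}(a) and Fubini's theorem for $p_A$, the class $\mu$ is the integral of the classes $\Psi_\chi(\mu')$ against $d\chi$. By (\ref{mackey}) and the uniqueness of direct integral decompositions for groups of type I, $Q(M)$ decomposes over $\mu$. For almost every $\chi$, the multiplicity of $\Psi_\chi(\sigma')$ in $Q(M)$ is $\mu'$-almost everywhere that of $\sigma'$ in $Q(M')$. By Lemma \ref{dict}(b), the reduced spaces and their local data are also the same. The conclusion at $\sigma$ asserts the existence of countably many continuous maps satisfying Borel conditions. It thus defines an analytic, hence measurable, subset of $\widehat H$, and Fubini's theorem shows that it holds almost everywhere. In the same way, each of the three last conditions holds for $M$ if and only if it holds for $M'$ for almost every $\chi$.
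\end{proof}

Taking $M=H\nu$, we see that $Q(H\nu,\tau)$ does not depend on the polarization used to construct it. Both possibilities in (3) occur with $M_\nu$ non compact. For the circle acting on $\C^2$ with weights $2$ and $-2$, all reduced spaces are non compact, the even characters have infinite multiplicity, and the odd ones are absent.

\begin{corollary}\label{cor}
Let $G$ be a Zariski connected real algebraic group, and $H$ an amenable algebraic subgroup. The conclusions of Theorem \ref{main} hold for $\Pi|_H$ in the following cases.
\begin{enumerate}
\item The group $G$ is amenable, $\Pi$ is any irreducible unitary representation of $G$, and $M$ is its coadjoint orbit.
\item The representation $\Pi$ is induced from an irreducible unitary representation, with orbit $O$, of an amenable algebraic subgroup $B\subset G$, and $M=\Ind_B^GO$.
\end{enumerate}
\end{corollary}

\begin{proof}
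The first case is the second one with $B=G$. The manifold $M$ is polarized for $G$, hence for $H$, and $Q(M)=\Pi$. Fix $\lambda\in O$. Then $M=(G\times L)/B(\lambda)$, where $L$ is the affine space of the extensions of $\lambda$ to $\mathfrak g$. Stabilizers are conjugate to subgroups of $B(\lambda)$, so their Lie algebras are solvable. The function $\dim Nm$ is the rank of a matrix with algebraic entries on $G\times L$, which is Zariski irreducible. So it has a single generic value.
\end{proof}

The first case, applied to $G\times G$, decomposes all tensor products. The second case with $H=G$ amenable decomposes all representations induced from algebraic subgroups. The reduced spaces are then the quotients by $B$ of the sets $\{f\in G\nu,\ f|_{\mathfrak b}\in O\}$. If $G$ is reductive, $B$ is a minimal parabolic subgroup and the parameter is regular, then $\Ind_B^GO$ is a coadjoint orbit of $G$, and $\Pi$ is the unitary principal series attached to it. Theorem \ref{main} also applies to $L^2(X)$, for a connected semi-algebraic $H$-manifold $X$, and to the Weil representation on $\cF(W)$. Here $M=T^*X$ or $W$, and the generic stabilizer must have a solvable Lie algebra.

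Suppose that $G$ is split solvable and connected. No compact group appears, and each piece is a symplectic vector space. So $\mult(\sigma)$ is the number of points of $M_\nu$ if this number is finite, and is infinite otherwise. This is the formula of \cite{CG} and \cite{Li} for these groups.

Suppose that $G$ is any Zariski connected solvable group. The groups $C$, $K$ and $S$ which appear are abelian, and the orbits $Y$ and $K\nu$ are points. The varieties $Z_i=W_i\red S_i$ are toric, and $\dim H^0(Z_i,\cE_i)$ is a sum of values of the partition function of the weights of $S_i$ in $W_i$. Thus the count of orbits is replaced by a count of lattice points.

Continuous spectrum and compact reduced spaces of positive dimension do occur together. In the tensor product of two representations of $SO(4)\ltimes\R^4$ which are non trivial on $\R^4$, the length of the total momentum runs over an interval. The reduced spaces are those of $(S^2)^3$ by a circle.

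In all the cases of Corollary \ref{cor}, $\Pi|_H$ has finite multiplicities exactly when the generic reduced spaces are compact, and then
$$\Pi|_H=\int^\oplus_{\cX(H)/H}Q(M_\nu,\tau)\,Q(H\nu,\tau)\,d\mu(\nu,\tau).$$

\end{document}
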